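\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{indentfirst}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\title{A Rado theorem for nonlinear equations\\ over finite fields}
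\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the polynomial equations that are partition regular on
large prime fields. After passing to a finite cover of the line, either
the only obstruction is Galois-theoretic, or the equation becomes linear
in a one-dimensional algebraic group and two conditions in Rado's style
decide the matter. The criterion is effective and depends only on the
Frobenius class of the prime. When it holds, a positive proportion of
all solutions is monochromatic. This answers a question of Di Nasso and
Luperi Baglini for all equations in three variables and for all normal
hypersurfaces, and it answers it for arbitrary equations if solutions on
the double locus are disregarded.
\end{abstract}

\section*{Introduction}

The Ramsey theory of equations grew out of a question about finite
fields. In 1916, in order to solve Fermat's equation modulo large primes,
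I.~Schur \cite{Sc} showed that $x+y=z$ has a monochromatic solution
whenever $\N$ is colored with finitely many colors. Equations with this
property are called \emph{partition regular}, or PR. The linear ones were
found in 1933 by R.~Rado \cite{R33}.

\smallskip\noindent
\textbf{Rado's Theorem.}
\emph{An equation $c_1x_1+\dots+c_nx_n=0$ with nonzero integer
coefficients is PR on $\N$ exactly when some nonempty subfamily of the
coefficients has sum zero.}

\smallskip
M.~Di Nasso and L.~Luperi Baglini \cite{DL} proposed to look for a
nonlinear version of this theorem, and gave general sufficient conditions
and general necessary conditions. Much has been learned since (see,
\emph{e.g.}, \cite{Mo,BLM,CLP,FKM}), but a criterion covering all
equations cannot be expected on the integers. Indeed, S.~Farhangi,
S.~Jackson and B.~Mance \cite{FJM} reduced Hilbert's tenth problem over
$\Q$ to partition regularity on $\Z\setminus\{0\}$, and a negative solution
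of that problem has recently been announced \cite{OA}.

Open Problem 3 of \cite{DL} asks whether necessary and sufficient
conditions in Rado's style exist when $\N$ is replaced by the
sufficiently large fields $\Fp$. The earlier results in this direction
concern particular families. In 2012, P.~Csikv\'ari, K.~Gyarmati and
A.~S\'ark\"ozy \cite{CGS} proved that Fermat's equations are PR on large
prime fields, and asked about $x^\alpha+y^\beta=z^\gamma$. In 2016,
B.~Green and T.~Sanders \cite{GS} found monochromatic quadruples
$x,y,x+y,xy$ in $\Fp$. Adapting their method, S.~Lindqvist \cite{Li} showed
that every coloring of $\Fp$ has $\gg p^2$ monochromatic solutions of
$x^\alpha+y^\beta=z^\gamma$. More recently, E.~Ackelsberg and V.~Bergelson
\cite{AB} treated the equations $P(x)-P(y)=Q(z)$, also in small
characteristic. Related density problems are studied in \cite{CLM,Ve}.

In this paper we treat an arbitrary equation $f(x_1,\dots,x_n)=0$, where
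$f$ has integer coefficients and, without loss of generality, is
squarefree. The \emph{double locus} $\Delta_f$ is the union of the
$(n-2)$-dimensional components of the singular locus of $f=0$. By Serre's
criterion it is the set of points where the hypersurface is not normal.
For instance, it is empty when the singularities have codimension at least
two in the hypersurface.

\smallskip\noindent
\textbf{Main Theorem.}
\emph{Let $n\ge3$ and let $f\in\Z[x_1,\dots,x_n]$ be nonconstant and
squarefree. One can compute from $f$ a finite Galois extension $E/\Q$ and
a union $\mathcal C$ of conjugacy classes of $\Gal(E/\Q)$ with the
following properties.
\begin{enumerate}
\item
For every $r$ there is $c>0$ such that, for all large $p$ with Frobenius
in $\mathcal C$, every $r$-coloring of $\Fp$ has at least $c\,p^{n-1}$
monochromatic solutions of $f=0$.
\item
There is $r_0$ such that, for all large $p$ with Frobenius outside
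$\mathcal C$, some $r_0$-coloring of $\Fp$ has no monochromatic solutions
except constant ones and ones lying on $\Delta_f$. If $n=3$, the second
exception can be omitted.
\end{enumerate}}

The criterion that singles out the good primes is Theorem
\ref{characterization}, and it can be described as follows. One
substitutes $x_i=\pi(v_i)$, where $\pi$ runs over the twists of a suitable
Galois cover of the line, and looks for components of the new equation
that are defined over $\Fp$. If the variables of $f$ cannot be separated
in the sense of Definition \ref{abelian}, then $f$ is PR as soon as there
is such a component. If they can, each such component has the form
$$\psi_1(v_1)+\dots+\psi_n(v_n)=0$$
in the additive group, a torus, or an elliptic curve. It is then PR
exactly when both of the following hold:
\begin{itemize}
\item
for $\psi=\psi_1+\dots+\psi_n$, the equation $\psi(a)+\psi(b)=\psi(c)$ has
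a solution;
\item
some nonempty subsum of the $\psi_i$ is constant, or two of the $\psi_i$
are independent.
\end{itemize}

In many cases the answer can be read off the coefficients. If $n\ge3$ and
$P_1,\dots,P_n$ are nonzero polynomials with no constant term, then
$\sum_i P_i(x_i)=0$ is PR on all large $\Fp$ unless $P_i=c_iP$ for a single
polynomial $P$ and the $c_i$ violate Rado's condition. In contrast with the
linear case, a generic equation of degree at least two with no constant
term is PR. So is Markov's equation $x^2+y^2+z^2=3xyz$, whereas $xz^2=2y$ is
PR only for $p\equiv\pm1 \bmod 8$.

We work in an ultraproduct of prime fields. For the sufficient conditions
(Section \ref{sufficient}), a coloring of a curve is transferred to a
compact model of its generalized Jacobian, where we prove a measurable
version of Rado's Theorem. For the necessary conditions (Section
\ref{necessary}), we build colorings from Frobenius classes and from
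characters of algebraic groups.

Several ingredients come from elsewhere. The use of a compact model
followed by a Ramsey argument follows \cite{GS,Li}. Lemma
\ref{regularity} is a form of T.~Tao's algebraic regularity lemma
\cite{Ta}, and for $n=3$ the Cauchy--Schwarz scheme of Lemma
\ref{dichotomy} is that of \cite{BT,Ta}. The alternative between
quasirandomness and a group is the phenomenon of Elekes and Szab\'o
\cite{ES,BB}, and we claim no novelty for it as such.\footnote{~To our
recollection, its connection with \cite{Ta} through the group
configuration was pointed out by E.~Hrushovski. We prove directly the
version that we need.} The passage from a differential relation to a
group adapts an argument of J.~Ax \cite{Ax72}, and coloring by direction
and scale goes back to Rado \cite{R45}.

\section{Preliminary definitions and results}

\subsection{Pseudofinite fields}

Throughout, $K$ is a nonprincipal ultraproduct of the fields $\Fp$, and
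$p$ also denotes its hyperfinite cardinality. The field $K$ has
characteristic zero, and $\Gal(\Kb/K)\cong\widehat\Z$ is generated by the
Frobenius $\sigma$. We regard $\Qb$ as a subfield of $\Kb$. Colorings are
internal and use finitely many colors. Functions to be averaged are
internal and bounded by a standard constant.

A \emph{component} of a variety always means a geometrically irreducible
component, and it is \emph{rational} if it is defined over $K$. We use two
classical results (see also \cite{FJ}).

\begin{itemize}
\item[(P1)] \emph{Lang--Weil} \cite{LW}. If $X$ is a $K$-variety of
dimension $d$, then $\st(|X(K)|/p^d)$ is the number of its rational
components of dimension $d$. In particular, a geometrically irreducible
$K$-variety has a Zariski dense set of $K$-points.
\item[(P2)] \emph{Ax} \cite{Ax68}. From a first-order sentence in the
language of rings one can compute a finite Galois extension $E/\Q$ and a
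union $\mathcal C$ of conjugacy classes of $\Gal(E/\Q)$ such that, for all
large $p$, the sentence holds in $\Fp$ exactly when the Frobenius of $p$ is
in $\mathcal C$. In particular, one can decide whether it holds for all
large $p$.
\end{itemize}

For $X$ of dimension $d$ we write
$\int_Xg=\st\big(p^{-d}\sum_{x\in X(K)}g(x)\big)$, and \emph{measure} on
$X(K)$ refers to this normalization. By a \emph{curve} $U$ we mean a smooth
geometrically irreducible affine curve over $K$.

\begin{defn}
An equation in $n$ unknowns ranging over $U(K)$ is \emph{PR on $K$} if
every coloring has at least $c\,p^{n-1}$ monochromatic solutions, for some
standard $c>0$ depending on the coloring. It is \emph{blocked} if there are
a coloring and a finite set $S$ such that every monochromatic solution has
a coordinate in $S$.
\end{defn}

If each element of $S$ is given a color of its own, a blocked equation is
left with only finitely many monochromatic solutions, all constant.
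Finitely many blocked equations can be blocked simultaneously by the
product coloring.

\begin{lem}\label{plane}
A nonzero equation $g(x,y)=0$ over $K$ that does not vanish on the diagonal
is blocked.
\end{lem}

\begin{proof}
Put in $S$ the roots of $g(x,x)$, and the constants defining any horizontal
or vertical lines contained in $g=0$. Outside $S$, the solutions form a
loopless graph of bounded degree, and such a graph has a proper coloring.
\end{proof}

\subsection{Covers and twists}

A \emph{cover} is a finite Galois extension $L$ of $\Q(x)$. The field $\Qb L$
is the function field of a curve $U$ over $\Qb$ with a finite \'etale Galois
map $\pi:U\to\A^1\setminus B$. Here $B$ is a finite set defined over $\Q$,
which we are free to enlarge. Let $\Gamma$ be the group of $\pi$.

There are $|\Gamma|$ automorphisms $\tau$ of $\Kb L$ that extend $\sigma$ and
fix $x$. The fixed field of $\tau$ is the function field of a curve $U_\tau$
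over $K$, with a map $\pi:U_\tau\to\A^1\setminus B$ that becomes the original
one over $\Kb$. We call $U_\tau$ a \emph{twist}, and
$X_\tau=\pi(U_\tau(K))$ an \emph{$L$-class}.

The fiber of $\pi$ above $a\in K\setminus B$ is a $\Gamma$-torsor, so each of
its points is fixed by exactly one $\tau$. These $\tau$ form one orbit under
conjugation by $\Gamma$. Hence the $L$-classes partition $K\setminus B$, and
the fibers of $U_\tau(K)\to X_\tau$ all have the same size. By (P1) each
class has positive measure. If $L'\subseteq L$, the $L$-classes refine the
$L'$-classes up to finite sets.

\subsection{Equations in a one-dimensional group}

Let $U$ be a curve, and let $\mm$ be a modulus over $K$ supported on the
points at infinity of $U$. The \emph{generalized Jacobian} $J=J_\mm$ is a
connected commutative algebraic group over $K$. It comes with a
$K$-morphism $\iota:U\to J$ such that $\iota(U)-\iota(U)$ generates $J$. We
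need the following facts.\footnote{~For (J1) and (J2) see
\cite[Chapter V]{Se}. Over $\Fp$, the points of $J$ form the ray class group
of degree zero. Weil's Riemann hypothesis for ray class characters
\cite[Appendix V]{We} bounds the sum of a nontrivial character over $U(\Fp)$
by $O(\sqrt p)$, with a constant depending only on the genus and on
$\deg\mm$. Since $J$ and $\iota$ spread out over a finitely generated
subring of $K$, this gives (J3). Property (J4) follows by applying (P1) to
the fibers.}

\begin{itemize}
\item[(J1)] The map $\iota^*$ is an isomorphism from the invariant
differentials on $J$ onto the differentials on the completed curve with
poles bounded by $\mm$.
\item[(J2)] If $\varphi$ is a $K$-morphism from $U$ to a commutative
algebraic group and $\mm$ is large enough, then $\varphi=h\circ\iota+b$ for a
$K$-homomorphism $h$ and a $K$-point $b$.
\item[(J3)] For every nontrivial internal character $\chi$ of $J(K)$, the
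average $\E_{v\in U(K)}\,\chi(\iota(v))$ is infinitesimal.
\item[(J4)] If $h:G_1\to G_2$ is a surjective $K$-homomorphism of connected
commutative algebraic groups, then $h(G_1(K))$ has finite index in $G_2(K)$.
The index is $1$ if $\ker h$ is connected.
\end{itemize}

Let $G$ be a connected one-dimensional algebraic group over $K$, written
additively. Thus $G$ is the additive group, a torus, or an elliptic curve.
In every case $G(K)$ is internally generated by two elements.

\begin{lem}\label{counting}
Let $n\ge3$, and let $\varphi_i=h_i\circ\iota+b_i:U\to G$ be nonconstant for
$i=1,\dots,n$. For functions $g_i$ on $U(K)$,
\begin{equation}\label{fourier}
\st\Big(p^{1-n}\!\!\sum_{\sum\varphi_i(v_i)=0}\ \prod_ig_i(v_i)\Big)
=\sum_\xi\prod_i\st\Big(\E_v\,g_i(v)\,\xi(\varphi_i(v))\Big).
\end{equation}
Here $\xi$ runs over the internal characters of $G(K)$. The series converges
absolutely, and each factor is nonzero for only countably many $\xi$.

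In particular, let $D=\sum_ih_i(J(K))$. The solutions of
$\sum\varphi_i(v_i)=0$ have measure $[G(K):D]$ if $\sum b_i\in D$, and there
are none otherwise.
\end{lem}

\begin{proof}
Write $\hat g_i(\xi)$ for the average on the right. By orthogonality, the sum
over solutions equals $|U(K)|^n|G(K)|^{-1}\sum_\xi\prod_i\hat g_i(\xi)$, and
both $|U(K)|$ and $|G(K)|$ are $(1+o(1))p$. The fibers of $\varphi_i$ are
bounded, so Parseval's identity gives $\sum_\xi|\hat g_i(\xi)|^2=O(1)$. Hence
only finitely many $\xi$ have $|\hat g_i(\xi)|>\varepsilon$. The terms with
$|\hat g_1(\xi)|\le\varepsilon$ contribute $O(\varepsilon)$, by Cauchy--Schwarz
applied to $\hat g_2$ and $\hat g_3$. This proves \eqref{fourier}.

For $g_i=1$, by (J3) only the characters trivial on $D$ survive, and each
contributes $\st\xi(\sum b_i)$. The index of $D$ is finite by (J4).
\end{proof}

\begin{defn}\label{group}
A \emph{group equation} on $U$ is an equation
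$$\psi_1(v_1)+\dots+\psi_n(v_n)=0,\qquad n\ge3,$$
where the $\psi_i:U\to G$ are nonconstant $K$-morphisms. We also require
that, for a nonzero invariant differential $\eta$ on $G$, each ratio
$\psi_i^*\eta/\psi_j^*\eta$ that is constant be an algebraic number.

Call $\psi_i,\psi_j$ \emph{independent} if $(\psi_i,\psi_j)(U)$ lies in no
translate of a proper algebraic subgroup of $G\times G$. With
$\psi=\psi_1+\dots+\psi_n:U\to G$, the \emph{Rado conditions} are:
\begin{itemize}
\item[(R1)] There are $a,b,c\in U(K)$ with $\psi(a)+\psi(b)=\psi(c)$.
\item[(R2)] Either $\sum_{i\in I}\psi_i$ is constant for some nonempty $I$, or
two of the $\psi_i$ are independent.
\end{itemize}
\end{defn}

Write $\psi_i=h_i\circ\iota+b_i$ and $h=\sum h_i$. A subsum
$\sum_{i\in I}\psi_i$ is constant exactly when $\sum_{i\in I}h_i=0$. The maps
$\psi_i,\psi_j$ are independent exactly when $(h_i,h_j):J\to G\times G$ is
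surjective. Moreover,
\begin{equation}\label{R1}
\text{(R1)}\ \Longleftrightarrow\ \textstyle\sum_i b_i\in h(J(K)).
\end{equation}
This is clear if $\psi$ is constant, and otherwise it is Lemma
\ref{counting} for the triple $\psi,\psi,-\psi$. So (R1) says that there is a
constant solution in the Jacobian, as in Rado's treatment of inhomogeneous
equations. If $h(u)+\sum b_i=0$ with $u\in J(K)$, we may replace $\iota$ by
$\iota-u$. This does not affect (J3), and the equation becomes
\begin{equation}\label{homogeneous}
h_1(\iota(v_1))+\dots+h_n(\iota(v_n))=0.
\end{equation}

\subsection{Abelian equations and their lifts}

By an \emph{irreducible equation} we mean an absolutely irreducible
polynomial $f$, with coefficients in $K\cap\Qb$, that involves each of its
$n\ge3$ variables. Let $V$ be its zero set and let
$f_i=\partial f/\partial x_i$. Any $n-1$ of the coordinates are algebraically
independent on $V$. Up to a factor, $\sum f_i\,dx_i=0$ is the only linear
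relation among the $dx_i$. We write $\acl(t)$ for the algebraic closure of
$\Qb(t)$ inside a large algebraically closed field containing $\Qb(V)$.

\begin{defn}\label{abelian}
The equation $f$ is \emph{abelian} if there are nonzero $\alpha_i\in\acl(x_i)$
such that, on $V$,
$$\alpha_1(x_1)\,dx_1+\dots+\alpha_n(x_n)\,dx_n=0.$$
Equivalently, $f_i/f_j=\alpha_i/\alpha_j$ for all $i,j$.
\end{defn}

\begin{defn}
A \emph{lift} of $f$ to a cover $L$ is a pair $(\tau,W)$, where $W$ is a
rational component of the hypersurface
$$f(\pi(v_1),\dots,\pi(v_n))=0\quad\text{in }U_\tau^n.$$
A \emph{linearization} of the lift is a group equation on $U_\tau$ that has
$W$ as its only rational component.
\end{defn}

\begin{lem}\label{linearization}
Let $f$ be abelian, and let $L$ be a cover such that $\Qb L$ contains all the
algebraic functions $\alpha_i(x)$. Include their singularities in $B$. Then
every lift of $f$ to $L$ has a linearization.
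\end{lem}

\begin{proof}
Let $(\tau,W)$ be a lift. Since $\pi$ is \'etale, $W$ dominates $V$. Since
$\Qb L$ is normal over $\Qb(x)$, there are nonzero regular differentials
$\omega_i$ on $U$, defined over $\Qb$, such that $\sum\omega_i(v_i)=0$ on $W$.
Any other such relation has the form $\omega_i'(v_i)=\lambda\,\omega_i(v_i)$
for a function $\lambda$ on $W$. This $\lambda$ is a function of $v_1$ alone
and also of $v_2$ alone, so it is constant. Thus the space of relations has
dimension one.

Let $J$ be the generalized Jacobian of $U_\tau$ for a modulus that bounds the
poles of all the $\omega_i$. Let $H\subseteq J^n$ be the algebraic subgroup
generated by the differences of points of $\iota^n(W)$. It is connected and
defined over $K$. Put $G=J^n/H$.

For some $N$, the alternating sum $W^{2N}\to H$ is dominant. As the
characteristic is zero, an invariant differential on $J^n$ therefore
vanishes on $H$ exactly when its pullback to $W$ vanishes. By (J1), the
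invariant differentials on $G$ correspond bijectively to the relations
above. Hence $\dim G=1$.

Let $h_i:J\to G$ be the quotient map on the $i$-th factor. Pick $w\in W(K)$
and set $\psi_i(v)=h_i(\iota(v)-\iota(w_i))$. Then $\sum\psi_i(v_i)=0$ on $W$,
and $(\psi_i^*\eta)_i$ is a nonzero constant multiple of $(\omega_i)_i$. So
the $\psi_i$ are nonconstant, and the constant ratios among the
$\psi_i^*\eta$ are algebraic.

Finally, $H$ is connected, so $\sum_ih_i(J(K))=G(K)$ by (J4). By Lemma
\ref{counting}, the solutions of the group equation have measure $1$. By
(P1), it has no rational component other than $W$.
\end{proof}

\section{Sufficient conditions for PR on $\Fp$}\label{sufficient}

\subsection{Group equations}

We begin with a measurable version of Rado's Theorem.

\begin{lem}\label{compact}
Let $Z,Z'$ be compact metrizable abelian groups, and let
$h_1,\dots,h_n:Z\to Z'$ be continuous open homomorphisms. Assume one of the
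following:
\begin{enumerate}
\item[(a)] $\sum_{i\in I}h_i=0$ for some nonempty $I$;
\item[(b)] $(h_1,h_2):Z\to Z'\times Z'$ is open.
\end{enumerate}
Then, for every finite Borel coloring of $Z$, the monochromatic points have
positive Haar measure in the group $H=\{z\in Z^n\mid\sum h_i(z_i)=0\}$.
\end{lem}

\begin{proof}
Call a random point of $Z$ \emph{diffuse} if its law is absolutely continuous
with respect to Haar measure. By the continuity of translation in $L^1$, if
$z$ is diffuse, then the probability that $z$ and $z+w$ have different colors
tends to $0$ as $w\to0$. Choose an open neighborhood $O$ of $0$ so small that
every color class of positive measure in $O$ has positive measure in every
neighborhood of $0$.

\emph{Step 1. There are a nonempty $I$ and diffuse points $z_i\in O$, for
$i\in I$, that satisfy $\sum_{i\in I}h_i(z_i)=0$ and are monochromatic with
positive probability.}

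In case (a), let all the $z_i$ equal one uniform point of $O$. In case (b),
put $\Phi=(h_1,-h_2)$, and take an open $O'\ni0$ with
$O'\times O'\subseteq\Phi(O)$. Let $a_1,\dots,a_N$ be independent uniform points
of $O'$. For $i<j$, choose $z_{ij}$ uniformly in $O\cap\Phi^{-1}(a_i,a_j)$,
which is a nonempty open subset of a coset of $\ker\Phi$. Each $z_{ij}$ is
diffuse, by Fubini's theorem.

If $N$ is large, Ramsey's Theorem shows that there always exist $i<j<l$ such
that $z_{ij}$ and $z_{jl}$ have the same color. So some fixed triple has this
property with positive probability. Since
$h_1(z_{jl})+h_2(z_{ij})=a_j-a_j=0$, we can take $I=\{1,2\}$, $z_1=z_{jl}$ and
$z_2=z_{ij}$.

\emph{Step 2. There is a random point of $H$ that has diffuse coordinates and
is monochromatic with positive probability.}

Let $A$ be a color class that contains all the $z_i$ with probability
$\delta>0$. Then $A$ has positive measure in every neighborhood of $0$. Fix
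$k\in I$. Choose an open $O_1\ni0$ such that translation by any element of
$O_1$ changes the color of $z_k$ with probability less than $\delta/2$. As
$h_k$ is open, there is an open $O_2\ni0$ such that
$-\sum_{j\notin I}h_j(d)\in h_k(O_1)$ for all $d\in O_2$.

Independently of the $z_i$, choose $d$ uniformly in $A\cap O_2$. Then choose
$w$ uniformly among the points of $O_1$ with $h_k(w)=-\sum_{j\notin I}h_j(d)$.
Replace $z_k$ by $z_k+w$, and put $z_j=d$ for $j\notin I$. The resulting point
is in $H$, has diffuse coordinates, and lies in $A^n$ with probability at
least $\delta/2$.

\emph{Step 3.} Add to this point an independent uniform point of a small
neighborhood of $0$ in $H$. If the neighborhood is small enough, the sum is
still monochromatic with positive probability. Its law is absolutely
continuous with respect to the Haar measure of $H$, and the lemma follows.
\end{proof}

\begin{thm}\label{groupPR}
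A group equation that satisfies {\rm(R1)} and {\rm(R2)} is PR on $K$.
\end{thm}

\begin{proof}
By (R1), we may write the equation in the form \eqref{homogeneous}. Fix an
$r$-coloring of $U(K)$. For a color class $A$ and an internal character $\chi$
of $J(K)$, put
$$\hat A(\chi)=\st\,\E_v\,1_A(v)\,\chi(\iota(v)).$$
By Lemma \ref{counting}, there is a countable group $\Xi$ of internal
characters of $G(K)$ that contains every $\xi$ with $\hat A(\xi\circ h_1)\ne0$
for some $A$. Let $\Theta$ be the group generated by all the $\xi\circ h_i$
with $\xi\in\Xi$. Let $Z$ and $Z'$ be the compact duals of the discrete groups
$\Theta$ and $\Xi$.

The map $\xi\mapsto\xi\circ h_i$ has finite kernel by (J4). So its dual, again
denoted $h_i:Z\to Z'$, has image of finite index and is open. In the same way,
if $\psi_i$ and $\psi_j$ are independent, then $(h_i,h_j):Z\to Z'\times Z'$ is
open. A relation $\sum_{i\in I}h_i=0$ on $J$ also holds on $Z$. By (R2), after
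renumbering, the hypotheses of Lemma \ref{compact} are satisfied.

Each $v\in U(K)$ determines the point $\chi\mapsto\st\chi(\iota(v))$ of $Z$. By
(J3), this map sends the Loeb measure of $U(K)$ to the Haar measure of $Z$.
Hence it sends the restriction of the Loeb measure to $A$ to a measure with a
Borel density $F_A:Z\to[0,1]$. We may assume $\sum_AF_A=1$ everywhere, and we
have $\int F_A\,\chi=\hat A(\chi)$ for $\chi\in\Theta$.

Let $H$ be as in Lemma \ref{compact}. Its annihilator is the image of $\Xi$
under $\xi\mapsto(\xi\circ h_i)_i$. If $\kappa$ is the order of the kernel of this
map, then
\begin{equation}\label{model}
\sum_{\xi\in\Xi}\prod_i\hat A(\xi\circ h_i)=\kappa\int_H\prod_iF_A(z_i)\,dz .
\end{equation}
Indeed, with a trigonometric polynomial in place of $F_A$, this is
orthogonality. Both sides are continuous under uniformly bounded
approximation in $L^2$. For the left side this follows from Cauchy--Schwarz
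and the finiteness of the kernels. For the right side it holds because each
projection $H\to Z$ has open image.

By \eqref{fourier}, the left side of \eqref{model} is the measure of the set of
solutions in $A^n$. Now color $z\in Z$ by the first $A$ with $F_A(z)\ge1/r$.
Lemma \ref{compact} shows that the right side is positive for some $A$.
\end{proof}

\subsection{Non-abelian equations}

We shall use the following \emph{specialization principle}. Let $F\supseteq\Qb$
be algebraically closed, let $t$ be a tuple that is algebraically independent
over $F$, and let $w_1,\dots,w_k$ be algebraic over $F(t)$. Say $w_j$ is
algebraic over $F_j(t)$, where $\Qb\subseteq F_j\subseteq F$ and $F_j$ is
algebraically closed. Then some $F$-algebra homomorphism $F[t,w]\to F$ sends
each $w_j$ into $F_j$.

To see this, take a polynomial equation for each $w_j$ over $F_j[t]$. Send $t$
to a point over $\Qb$ where no leading coefficient vanishes, and extend by
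integrality. By adjoining inverses, we can also keep finitely many given
elements nonzero.

A real function $g$ on $K$ is \emph{$L$-balanced} if its average on every
$L$-class is infinitesimal.

\begin{lem}\label{regularity}
Let $Y$ be a variety of pure dimension over $\Qb$, and let
$(z,t):Y\to\A^1\times\A^m$ be dominant on every component. There is a cover $L$
with the following property. For every $K$ and every $K$-form of $Y$ and
$(z,t)$, one has
$$\int_Yg(z)\,b(t)=0$$
whenever $g$ is $L$-balanced and $b$ is bounded.
\end{lem}

\begin{proof}
After removing a subvariety of lower dimension, we may assume that $(z,t)$ is
smooth. Let $Y_2=Y\times_{\A^m}Y$, which is smooth over the space of triples
$(z,z',t)$. Let $(y,y')$ be the generic point of a component of $Y_2$.

We claim that every $\beta\in\Qb(y,y')\cap\acl(z,z')$ lies in the compositum
$\acl(z)\acl(z')$. Choose transcendence bases $u$ of $y$ over $(z,t)$ and $u'$ of
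$y'$ over $(z',t)$. By dimension, $z,z',t,u,u'$ are algebraically independent.
Write $\beta$ as a rational function of $(y,y')$, and specialize $(t,u,u')$ over
$F=\acl(z,z')$. This fixes $\beta$, sends $y$ into $\acl(z)$, and sends $y'$ into
$\acl(z')$. The claim follows.

So there is a cover $L$ such that every component of the pullback of $Y_2$
along $\pi\times\pi:U\times U\to\A^2$ has geometrically irreducible generic
fiber. Over a dense open subset of $U\times U$, the components of a fiber are
then in natural bijection with the components of the pullback.

Now fix a $K$-form and twists $\tau,\tau'$. Above the $K$-points of
$U_\tau\times U_{\tau'}$ in that open set, the bijection commutes with $\sigma$.
Hence, outside a plane curve, the number of rational components of the fiber
of $Y_2$ above $(z,z')\in X_\tau\times X_{\tau'}$ is a constant $\nu(\tau,\tau')$.
By Cauchy--Schwarz in $t$, and by (P1) applied to these fibers,
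$$\Big|\int_Yg(z)b(t)\Big|^2\ll\int_{Y_2}g(z)g(z')
=\sum_{X_\tau,X_{\tau'}}\nu(\tau,\tau')\int_{X_\tau}g\int_{X_{\tau'}}g=0.\qedhere$$
\end{proof}

For an irreducible equation $f$ and real functions $g_i$ on $K$, put
$$\Lambda(g_1,\dots,g_n)=\int_V\prod_ig_i(x_i).$$
We may integrate instead over the dense open set $V^\circ$ where all $f_i\ne0$.
On $V^\circ$, every projection that forgets one coordinate is \'etale.

\begin{lem}\label{dichotomy}
If $f$ is not abelian, there are an index $a$ and a cover $L_1$ such that
$\Lambda(g_1,\dots,g_n)=0$ whenever $g_a$ is $L_1$-balanced.
\end{lem}

\begin{proof}
\emph{The case $n=3$.} Call the variables $x,y,z$. Let $Y$ be the variety of
tuples $(x_0,x_1,y_0,y_1,z_{00},z_{01},z_{10},z_{11})$ with
$(x_i,y_j,z_{ij})\in V^\circ$ for all $i,j$. It is \'etale over the space of
$(x_0,x_1,y_0,y_1)$. Applying Cauchy--Schwarz twice gives
$$|\Lambda|^4\ll\int_Y\prod_{i,j}g_3(z_{ij}).$$
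If the map $(z_{ij}):Y\to\A^4$ is dominant on every component, Lemma
\ref{regularity} concludes the proof.

Suppose it is not. Let $\rho_{ij}$ be the value of $f_1/f_2$ at
$(x_i,y_j,z_{ij})$. Then $dz_{ij}$ is a nonzero multiple of
$\rho_{ij}\,dx_i+dy_j$. These four forms are dependent on some component, and
there
$$\rho_{00}\,\rho_{11}=\rho_{01}\,\rho_{10},\qquad\rho_{ij}\in\acl(x_i,y_j).$$
Specializing $x_1,y_1$ over $\acl(x_0,y_0)$, we obtain
$f_1/f_2=\alpha(x)/\beta(y)$ with nonzero algebraic functions $\alpha,\beta$.
Hence $\alpha\,dx+\beta\,dy+\gamma\,dz=0$ on $V$, where $\gamma=\beta f_3/f_2$.
Differentiating gives $d\gamma\wedge dz=0$, so $\gamma\in\acl(z)$. Thus $f$ is
abelian, a contradiction.

\emph{The case $n\ge4$.} Suppose first that there are distinct indices $a,b,j,l$
with $f_j/f_l\notin\acl(t)$, where $t$ is the tuple of all variables except $x_a$
and $x_b$. Let $Y$ be the fiber product of two copies of $V^\circ$ over $t$. By
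Cauchy--Schwarz,
$$|\Lambda|^2\ll\int_Yg_a(x_a)\,g_b(x_b)\,g_a(x_a')\,g_b(x_b').$$
The functions $x_a,x_a',t$ are local coordinates on $Y$, and
$$\Big(\frac{\partial x_b}{\partial x_j},\frac{\partial x_b}{\partial x_l}\Big)
=-\frac{1}{f_b}\,(f_j,f_l).$$
The same formula holds for $x_b'$ in the second copy. If these two vectors were
proportional on a component, then $f_j/f_l$ would lie in
$\acl(x_a,t)\cap\acl(x_a',t)=\acl(t)$. So $(x_a,x_b,x_a',x_b'):Y\to\A^4$ is dominant
on every component, and Lemma \ref{regularity} applies.

Suppose now that there are no such indices. Fix $j\ne l$ and $a\notin\{j,l\}$.
The $x_i$ with $i\ne a$ are algebraically independent. Intersecting the fields
$\acl(t)$ over all choices of $b$, we get $f_j/f_l\in\acl(x_j,x_l)$.

For $j\ne1$, choose $l\notin\{1,j\}$. The variables $x_1,x_j,x_l$ are
algebraically independent. Specializing $x_l$ in the identity
$f_1/f_j=(f_1/f_l)/(f_j/f_l)$, we obtain
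$$f_1/f_j=\beta_j(x_1)/\alpha_j(x_j)$$
with nonzero algebraic functions $\beta_j,\alpha_j$. For distinct $j,l\ne1$, the
ratio $\beta_j/\beta_l$ then lies in $\acl(x_1)\cap\acl(x_j,x_l)=\Qb$. After
rescaling, all the $\beta_j$ equal one function $\alpha_1$. Again $f$ is abelian,
a contradiction.
\end{proof}

Let $\E_Lg$ be the function that equals, on each $L$-class, the average of $g$
on that class.

\begin{thm}\label{nonabelianPR}
Let $f$ be a non-abelian irreducible equation. For every sufficiently large
cover $L$,
\begin{equation}\label{mixing}
\Lambda(g_1,\dots,g_n)=\Lambda(\E_Lg_1,\dots,\E_Lg_n).
\end{equation}
If $f$ has a lift to such a cover, then $f$ is PR on $K$.
\end{thm}

\begin{proof}
Take $a$ and $L_1$ from Lemma \ref{dichotomy}, say $a=1$. If $g_1$ is the
indicator function of an $L_1$-class $X_\tau$, then $\Lambda$ is a constant
multiple of the integral of $\prod_{i\ge2}g_i(x_i)$ over
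$V^\circ\times_{\A^1}U_\tau$, where the fiber product is taken along $x_1$. This
variety is \'etale over the space of $(x_2,\dots,x_n)$, and it is a $K$-form of
$V^\circ\times_{\A^1}U$. By Lemma \ref{regularity}, there is a cover $L_2$ such that
$\Lambda=0$ whenever $g_1$ is constant on the $L_1$-classes and some $g_i$ with
$i\ge2$ is $L_2$-balanced. For any cover $L\supseteq L_1L_2$ we obtain
\begin{align*}
\Lambda(g_1,\dots,g_n)&=\Lambda(\E_{L_1}g_1,g_2,\dots,g_n)\\
&=\Lambda(\E_{L_1}g_1,\E_Lg_2,\dots,\E_Lg_n)=\Lambda(\E_Lg_1,\dots,\E_Lg_n).
\end{align*}
The last step uses that $\E_Lg_1-\E_{L_1}g_1$ is $L_1$-balanced.

Now let $(\tau,W)$ be a lift to $L$, and fix an $r$-coloring. Some color class $A$
occupies at least a fraction $1/r$ of $X_\tau$. By \eqref{mixing},
$$\Lambda(1_A,\dots,1_A)\ge r^{-n}\,\Lambda(1_{X_\tau},\dots,1_{X_\tau}).$$
The right side is positive by (P1), because $W(K)$ maps into $V(K)\cap X_\tau^n$
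with bounded fibers.
\end{proof}

Lifts can often be found by looking near the origin.

\begin{cor}\label{origin}
Let $f$ be a non-abelian irreducible equation over $\Q$ with no constant term.
Assume that its homogeneous part of least degree is $\sum a_ix_i^d$, with at
least three $a_i\ne0$. Then $f$ is PR on every $K$, and hence on all large $\Fp$.
\end{cor}

\begin{proof}
Given a cover $L$, embed $\Kb L$ in $\Kb((s))$ with $x=s^e$, by Puiseux's theorem.
Let $\tau$ be induced by the action of $\sigma$ on coefficients. The function field
of $U_\tau$ is then contained in $K((s))$. Substituting $sy$ for $s$, we see that
$U_\tau$ has a $K((s))$-point above $(sy)^e$ for every unit $y\in K[[s]]$.

The hypersurface $\sum a_iy_i^{de}=0$ is geometrically irreducible. By (P1) it has
a $K$-point with nonzero coordinates, and such a point is nonsingular. By
Hensel's lemma, it extends to a nonsingular zero $((sy_1)^e,\dots,(sy_n)^e)$ of
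$f$, where the $y_i$ are units of $K[[s]]$. So the pulled back hypersurface in
$U_\tau^n$ has a nonsingular $K((s))$-point. The unique component through this
point is fixed by $\sigma$, and therefore it is a lift.
\end{proof}

\begin{ex}
Let $f\in\Z[x_1,\dots,x_n]$, with $n\ge3$, have no constant term, and let all its
linear coefficients be nonzero. Let $x_n=\varphi(x_1,\dots,x_{n-1})$ be the power
series solution of $f=0$ at the origin. If
$$\partial_1\partial_2\log\big(\partial_1\varphi/\partial_2\varphi\big)\ne0,$$
then the factor of $f$ through the origin is not abelian, so $f$ is PR on all
large $\Fp$. The nonvanishing of this expression at the origin is a Zariski open
condition on the coefficients. It holds for
$\varphi=x_1+\dots+x_{n-1}+x_1^2+x_1x_2$. Thus, in every degree at least two, a
generic equation with no constant term is PR on all large $\Fp$.
\end{ex}

\begin{ex}
Consider Markov's equation $x^2+y^2+z^2=3xyz$. On the surface, $f_1/f_2$ vanishes
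along the curve $2x=3yz$, $4y^2+4z^2=9y^2z^2$. Both $x$ and $y$ are nonconstant on
this curve, so a quotient $\alpha(x)/\beta(y)$ cannot vanish along it. Hence the
equation is not abelian, and it is PR on all large $\Fp$.
\end{ex}

\section{Necessary conditions for PR on $\Fp$}\label{necessary}

The colorings that we need come from a torus.

\begin{lem}\label{torus}
Let $c_1,\dots,c_n$ be integer matrices acting on $\T=\R^d/\Z^d$. Assume that
$c_I=\sum_{i\in I}c_i$ is nonsingular for every nonempty $I$. Then $\T$ has a
finite coloring in which every monochromatic solution of $\sum c_iu_i=0$ has its
coordinates in a fixed finite set.
\end{lem}

\begin{proof}
Let $c=\sum_ic_i$, and let $\T_0$ be its kernel, which is finite. Give each point
of $\T_0$ a color of its own. Take disjoint open balls around the points of
$\T_0$, of radius $\delta$. Choose $\delta$ so small that, for $|w_i|<\delta$, a
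relation $\sum c_iw_i=0$ in $\T$ already holds in $\R^d$.

Outside the balls, $cu$ stays away from $0$. So if we color this region by cells
of small diameter, it contains no monochromatic solution.

Fix a small $\varepsilon>0$ and an integer $N\ge\varepsilon^{-2}$. For $u\in\T_0$ and
$0<|w|<\delta$, color the point $u+w$ by three data: the point $u$, the cell of
$w/|w|$ in a partition of the sphere into sets of diameter at most $\varepsilon$,
and $\lfloor\varepsilon^{-1}\log|w|\rfloor\bmod N$.

A monochromatic solution $(u+w_i)_i$ would satisfy $\sum c_iw_i=0$ in $\R^d$. Let
$w$ be a longest $w_i$. Let $I$ be the set of those $i$ for which
$\lfloor\varepsilon^{-1}\log|w_i|\rfloor$ is largest. Then
$|w_i-w|=O(\varepsilon)|w|$ for $i\in I$. For $i\notin I$ we have
$|w_i|\le e^{-(N-1)\varepsilon}|w|=O(\varepsilon)|w|$. Hence
$|c_Iw|=O(\varepsilon)|w|$. For small $\varepsilon$ this contradicts the
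nonsingularity of $c_I$.
\end{proof}

\begin{thm}\label{groupblocked}
A group equation that fails {\rm(R1)} or {\rm(R2)} is blocked.
\end{thm}

\begin{proof}
Suppose that (R1) fails, and put $b=\sum b_i$. By \eqref{R1}, some internal
character of $G(K)$ is trivial on $h(J(K))$ but not on $b$. A suitable power $\xi$
of it satisfies $|\xi(b)-1|\ge1$, and $\xi(\psi(v))=\xi(b)$ for all $v\in U(K)$.
Divide the circle into arcs of length less than $1/n$. Color $v$ by the arcs
containing $\xi(\psi_1(v)),\dots,\xi(\psi_n(v))$. For a monochromatic solution we
would have
$$|1-\xi(b)|=\Big|\prod_i\xi(\psi_i(v_i))-\prod_i\xi(\psi_i(v_1))\Big|<1,$$
a contradiction.

Suppose now that (R1) holds and (R2) fails, and write the equation as
\eqref{homogeneous}. Each $(h_i,h_j)$ has one-dimensional image, so all the
kernels $\ker h_i$ have the same identity component. Let $q:J\to G'$ be the
quotient by this component. Then $\dim G'=1$, and $h_i=\varphi_i\circ q$ for
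$K$-isogenies $\varphi_i:G'\to G$. Choose a $K$-isogeny $\varphi:G\to G'$, and put
$c_i=\varphi\circ\varphi_i$. Every solution of the equation satisfies
$$\sum_ic_i\,q(\iota(v_i))=0.$$
Since (R2) fails, all the nonempty subsums $c_I$ are nonzero.

We may assume that $R=\Z[c_1,\dots,c_n]$ is an order in a number field. This is
automatic if $G'$ is a torus or an elliptic curve. If $G'$ is the additive group,
the $c_i$ are elements of $K$, and their ratios
$c_i/c_j=\psi_i^*\eta/\psi_j^*\eta$ are algebraic by Definition \ref{group}. In that
case we rescale $\varphi$ so that all the $c_i$ are algebraic integers.

The nonzero elements of $R$ act by nonsingular integer matrices on the torus
$\T=\Hom(R,\R/\Z)^2$. Since $G'(K)$ is internally generated by two elements, two
internal characters $\chi_1,\chi_2:G'(K)\to{}^*(\R/\Z)$ separate its points. Then
$$\theta(u)=\big(a\mapsto\chi_1(au),\ a\mapsto\chi_2(au)\big)$$
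is an injective, internal, $R$-linear map $G'(K)\to{}^*\T$. Transfer the coloring of
Lemma \ref{torus} to ${}^*\T$, and pull it back along $\theta\circ q\circ\iota$. This
map has finite fibers, so the resulting coloring blocks the equation.
\end{proof}

We can now put the two sides together. Call a cover \emph{adapted} to an
irreducible equation $f$ if it is large enough for Lemma \ref{linearization} when
$f$ is abelian, and for Theorem \ref{nonabelianPR} when it is not. A lift to an
adapted cover is a \emph{Rado lift} if $f$ is non-abelian, or if its linearization
satisfies (R1) and (R2).\footnote{~The choice of linearization does not matter. By
Theorems \ref{groupPR} and \ref{groupblocked}, the two conditions hold exactly when
every coloring makes a subset of $W(K)$ of positive measure monochromatic.}

\begin{thm}\label{characterization}
Let $f$ be an irreducible equation, and let $L$ be an adapted cover. If $f$ has a
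Rado lift to $L$, then $f$ is PR on $K$. Otherwise, the set of solutions of $f=0$
outside $\Delta_f$ is blocked.
\end{thm}

\begin{proof}
Let $(\tau,W)$ be a Rado lift. If $f$ is not abelian, apply Theorem
\ref{nonabelianPR}. If $f$ is abelian, pull back a given coloring to $U_\tau(K)$, and
apply Theorem \ref{groupPR} to the linearization. By (P1), almost all its
solutions lie on $W$. They project to solutions of $f=0$ with bounded fibers.

Now assume that there is no Rado lift. Choose one twist $\tau$ for each $L$-class,
and an internal section $s_\tau:X_\tau\to U_\tau(K)$ of $\pi$. If $f$ is abelian, then
for each of the finitely many lifts $(\tau,W)$, Theorem \ref{groupblocked} gives a
coloring of $U_\tau(K)$ that blocks its linearization. Color $a\in X_\tau$ by $\tau$,
together with the colors of $s_\tau(a)$ in all these colorings. Let $S$ consist of
$B\cap K$ and the images under $\pi$ of their finite exceptional sets.

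Suppose that $(a_1,\dots,a_n)\notin\Delta_f$ is a monochromatic solution with no
coordinate in $S$. All the $a_i$ lie in one class $X_\tau$, and $v=(s_\tau(a_i))_i$ is
a $K$-point of the pulled back hypersurface. Since $\pi$ is \'etale, that
hypersurface is normal at $v$. So $v$ lies on exactly one component $W$. This
component is fixed by $\sigma$, and hence $(\tau,W)$ is a lift.

If $f$ is not abelian, this is a Rado lift, contrary to our assumption. If $f$ is
abelian, then $v$ is a monochromatic solution of the linearization that avoids
the exceptional set. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix a cover adapted to all those absolutely irreducible factors of $f$ over $\Qb$
that involve at least three variables. We regard each factor as an equation in
the variables it involves. Consider the following property of $K$.
\begin{itemize}
\item[$(*)$] Either $f$ has a factor $x_i-x_j$, or some absolutely irreducible factor
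of $f$ is defined over $K$, involves at least three variables, and has a Rado lift.
\end{itemize}

\emph{If $(*)$ holds, then $f$ is PR on $K$.} For a factor $x_i-x_j$ this is clear. For
a factor with a Rado lift, Theorem \ref{characterization} gives a color class that
contains a positive measure of its solutions. Such a class has positive measure
itself, so the remaining variables can be chosen freely in it.

\emph{If $(*)$ fails, then some coloring has only constant monochromatic solutions
outside $\Delta_f$.} Indeed, a $K$-point of $f=0$ outside $\Delta_f$ lies on a unique
absolutely irreducible factor. This factor is defined over $K$ and is normal at the
point. Block all the factors defined over $K$, using Lemma \ref{plane} and Theorem
\ref{characterization}, and give each exceptional element a color of its own.

If $n=3$, then $\Delta_f$ is a union of curves. Take one that is irreducible over $\Q$
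and is not the diagonal. Its projection to some pair of coordinates is contained
in a plane curve that does not contain the diagonal, so it is blocked by Lemma
\ref{plane}. The points of the diagonal are constant anyway.

\emph{Property $(*)$ is expressed by a first-order sentence computable from $f$.} The
Jacobian conditions in the proof of Lemma \ref{dichotomy} decide whether a factor
is abelian, since abelian equations fail them. If it is, one finds the $\alpha_i$ by
search. If it is not, the covers of Lemma \ref{regularity} are found by searching
for a field over which the components of a given generic fiber are defined. So an
adapted cover can be computed.

The twists and lifts are varieties of bounded degree, and the twists split over the
extension of $K$ of degree $[L:\Q(x)]$. Dimension and geometric irreducibility in
bounded degree are first-order properties, by quantifier elimination for
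algebraically closed fields. The same is true of (R1) and (R2).\footnote{~Two maps
are dependent exactly when the closure of their joint image is closed under
$(a,b,c)\mapsto a+b-c$.}

So, for each $M$, we can write a sentence $\rho_M$ saying that every lift of every
abelian factor has a linearization described by at most $M$ polynomials of degree
at most $M$ in at most $M$ variables. By Lemma \ref{linearization}, every $K$
satisfies some $\rho_M$. Hence one $\rho_M$ holds in all large $\Fp$, since otherwise
an ultraproduct of exceptions would satisfy none. By (P2) we can find such an $M$.
With this bound, $(*)$ becomes a first-order sentence $\theta$. Let $E$ and
$\mathcal C$ be given by (P2) for $\theta$.

If statement (1) failed for some $r$, there would be infinitely many fields $\Fp$
satisfying $\theta$, with $r$-colorings that have $o(p^{n-1})$ monochromatic
solutions. In their ultraproduct, $(*)$ would hold and $f$ would not be PR. If
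statement (2) failed, there would be fields $\Fp$ not satisfying $\theta$ in which the
number of colors needed tends to infinity. In their ultraproduct, $(*)$ would fail,
so a suitable finite internal coloring would exist. By \L o\'s's theorem, this is a
contradiction.
\end{proof}

When the variables are already separated, no cover is needed, and the double locus
plays no role.

\begin{cor}\label{diagonal}
Let $n\ge3$, and let $P_1,\dots,P_n\in\Z[x]$ be nonconstant. Consider the equation
$$P_1(x_1)+\dots+P_n(x_n)=0$$
and the following conditions.
\begin{itemize}
\item $\sum_iP_i(x)$ is not a nonzero constant.
\item Either $\sum_{i\in I}P_i(x)$ is constant for some nonempty $I$, or the
derivatives $P_i'$ are not all proportional.
\end{itemize}
If both hold, then every $r$-coloring of a large $\Fp$ has $\gg_r p^{n-1}$
monochromatic solutions. Otherwise, every large $\Fp$ has a coloring with boundedly
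many colors whose monochromatic solutions are all constant.
\end{cor}

\begin{proof}
This is a group equation on $\A^1$ with values in the additive group, and the second
condition is (R2). The group $(K,+)$ is divisible, so it has no proper subgroup of
finite index. By \eqref{R1} and (J4), the first condition is therefore (R1). Apply
Theorems \ref{groupPR} and \ref{groupblocked} in every $K$.
\end{proof}

Let us illustrate the different obstructions.

\begin{ex}
Corollary \ref{diagonal} contains Lindqvist's theorem on $x^\alpha+y^\beta=z^\gamma$.
It also shows that $x^2+y^2=3z^3$ is PR on all large $\Fp$. On the other hand,
$x^2+y^2=3z^2$ fails (R2), and $x^2+y^2=2z^2+1$ fails (R1).
\end{ex}

\begin{ex}
On nonzero elements, $xz^2=2y$ is a group equation in the multiplicative group, with
$\psi_1=v$, $\psi_2=1/(2v)$ and $\psi_3=v^2$. The product $\psi_1\psi_2$ is constant, so
(R2) holds. Condition (R1) reads $(ab/c)^2=2$. So, for large $p$, the equation is PR
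exactly when $p\equiv\pm1\bmod8$.
\end{ex}

\begin{ex}
Let $a,b,c$ be nonzero integers, and consider the quadric
$$a^4x^2+b^4y^2+c^4z^2=2\,(a^2b^2xy+b^2c^2yz+c^2a^2zx).$$
It is abelian, and $\Q(\sqrt x)$ is an adapted cover. On either twist, the lifts are
$av_1\pm bv_2\pm cv_3=0$. So the quadric is PR on large $\Fp$ exactly when, for some
choice of signs, a nonempty subsum of $\pm a,\pm b,\pm c$ vanishes. It is PR for
$(a,b,c)=(1,1,3)$, and it is not for $(1,2,4)$.
\end{ex}

\section{Final remarks and open questions}

The same tools characterize the equations that can be solved in every dense set.

\begin{prop}
Let $f$ be an irreducible equation, and let $L$ be an adapted cover. The following are
equivalent.
\begin{enumerate}
\item Every internal subset of $K$ of positive measure contains a positive measure of
solutions of $f=0$.
\item Every twist carries a lift which, if $f$ is abelian, has a linearization with
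$\psi_1+\dots+\psi_n=0$ identically.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (2). A set of positive measure has positive measure in some $X_\tau$. If $f$ is
not abelian, we conclude by \eqref{mixing}. If $f$ is abelian, let $A$ be the preimage
of the set in $U_\tau(K)$, and use \eqref{model}. Since $\sum h_i=0$, the group $H$
contains all constant tuples. Apply Step 3 of Lemma \ref{compact} to $(z,\dots,z)$,
where $z$ is uniform in $\{F_A>0\}$. It shows that the integral is positive.

Assume that (2) fails for $\tau$. If $f$ is not abelian, then $X_\tau$ contains no
solution outside $\Delta_f$. If $f$ is abelian, then $\psi\ne0$ for every lift on
$U_\tau$. For each lift choose a character $\xi$ of $G(K)$ as follows. If $\psi$ is
constant, take $|\xi(\psi)-1|\ge1$. Otherwise take $\xi$ of infinite order, so that
$\xi\circ\psi$ is equidistributed on the circle, by (J3) and (J4).

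For small $\varepsilon$, all the functions $\xi\circ\psi$ are at distance at least
$\varepsilon$ from $1$ on a subset of $s_\tau(X_\tau)$ of positive measure. Pass to a
further subset of positive measure on which every $\xi\circ\psi_i$ varies by less than
$\varepsilon/n$. As in Theorems \ref{groupblocked} and \ref{characterization}, its image
in $K$ contains no solution outside $\Delta_f$.
\end{proof}

The Main Theorem does not describe the monochromatic solutions that lie on $\Delta_f$
when $n\ge4$. This is really a question about systems. For instance, when
$p\equiv\pm3\bmod8$, the equation $g^2=2h^2$ is equivalent to the system $g=h=0$. Systems
include the pattern $x,y,x+y,xy$ of \cite{GS} and arithmetic progressions of any
length, which our arguments do not reach.

\bigskip\noindent
\textbf{Open Problem 1.}
\emph{Is it decidable whether a finite system of polynomial equations is PR on all large
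prime fields?}

\bigskip
We have used characteristic zero to pass from differentials to groups. In a fixed
characteristic, additive polynomials create new obstructions, as is already visible in
\cite{AB}.

\bigskip\noindent
\textbf{Open Problem 2.}
\emph{What is the analogue of Theorem \ref{characterization} for the fields
$\mathbb F_{p^k}$, where $p$ is fixed and $k$ is large?}

\bigskip
Finally, our proof gives no bound for the proportion of monochromatic solutions in the
abelian case.

\bigskip\noindent
\textbf{Open Problem 3.}
\emph{For a fixed equation, how fast can the constant $c$ in the Main Theorem decay as the
number of colors grows?}

\end{document}
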